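\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=0.9in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\s}{\mathsf{s}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Roughening threshold in the inverse-square Gaussian chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
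\maketitle

\begin{abstract}
We consider integer heights on a ring, with a quadratic interaction whose couplings are asymptotic to $\beta/n^2$ at distance $n$. We prove that the roughening transition takes place at $\beta=1$, whatever the couplings at short distance. For $\beta>1$ the variance is bounded. For $\beta<1$ it agrees with that of the real-valued chain up to a bounded error, and the two chains have the same scaling limit. At $\beta=1$, under a regularity assumption on the tail, it is logarithmic with a strictly smaller coefficient. The same holds when the integer constraint is replaced by a cosine potential of any strength. This establishes, on the lattice, the phase diagram predicted by Schmid and Bulgadaev.

The proof compares the chain with an exactly solvable model on a cylinder. An excess $\beta>1$ pays for a quasiconformal deformation of the cylinder, after which the solvable model is localised.
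\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $(J_n)_{n\geq1}$ be nonnegative couplings with $J_1>0$ and $n^2J_n\to1$. For $\beta>0$ and a height function $\phi$ on the ring $\Z_L=\Z/L\Z$, $L\geq2$, set
\begin{equation}\label{E:H}
H_L(\phi)=\beta\sum_{x\in\Z_L}\sum_{n\geq1}J_n(\phi_{x+n}-\phi_x)^2 .
\end{equation}
Heights are always considered up to a global integer shift. The \emph{discrete Gaussian chain} is the law on integer heights proportional to $e^{-H_L}$. The \emph{sine-Gordon chain} of strength $v\geq0$ is the law on real heights with density proportional to
\[
\exp\Big(-H_L(\phi)+v\sum_{x\in\Z_L}\cos2\pi\phi_x\Big).
\]
We regard the discrete chain as the case $v=\infty$. The roughness of the interface is measured by
\[
\sigma_L^2(v)=\E\big[(\phi_0-\bar\phi)^2\big],\qquad\text{where }\bar\phi=\frac1L\sum_x\phi_x .
\]
When $v=0$ the model is Gaussian and $\sigma_L^2(0)\sim\log L/(2\pi^2\beta)$. The question is whether a periodic potential can remove this divergence. Three results are known for the discrete chain.
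\begin{itemize}
\item Kjaer and Hilhorst \cite{KH} found that the couplings $J_n=(n^2-1/4)^{-1}$ are self-dual under $\beta\leftrightarrow1/\beta$. At $\beta=1$ their variance is exactly half the Gaussian one.
\item Fr\"ohlich and Zegarlinski \cite{FZ} proved localisation when $\beta$ is large.
\item Garban \cite{Garban} proved, for small $\beta$ and a class of couplings, that the integers are \emph{invisible}: the scaling limit is the Gaussian one, with the same value of $\beta$.
\end{itemize}

The sine-Gordon chain is the discretised path integral of a quantum particle in a periodic potential with Ohmic friction. For this system Schmid \cite{Schmid} and Bulgadaev \cite{Bulgadaev} predicted a transition at $\beta=1$, independently of $v$ and of the short-range couplings; see also \cite{GHM,FisherZwerger}. The prediction joins two perturbative regimes by duality, and its validity outside these regimes has been disputed \cite{MSOA}. To our knowledge the threshold has not been determined rigorously for any choice of couplings. Even in the self-dual case, duality alone does not exclude an interval of values of $\beta$ on which the interface is rough but the integers remain visible. The purpose of this paper is to prove the prediction.

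\subsection{Main results}

\begin{theorem}\label{T:main}
Let $v\in(0,\infty]$.
\begin{enumerate}
\item[(i)] If $\beta>1$, then $\sup_L\sigma_L^2(v)<\infty$.
\item[(ii)] If $\beta<1$, then $\sigma_L^2(v)=\sigma_L^2(0)+O(1)$ as $L\to\infty$.
\item[(iii)] If $\beta=1$ and $\sum_nn^2|J_n-n^{-2}|<\infty$, then there is $c>0$ such that, for all large $L$,
\[
c\,\sigma_L^2(0)\leq\sigma_L^2(v)\leq(1-c)\,\sigma_L^2(0).
\]
\end{enumerate}
\end{theorem}

In particular, the coefficient of $\log L$ jumps at the transition. The next statement describes the two phases in Fourier space.

\begin{notation}
We write $\T_L=\{k\in\frac{2\pi}L\Z:-\pi<k\leq\pi,\ k\neq0\}$, $\hat\phi(k)=\sum_x\phi_xe^{-ikx}$ and $\s(k)=L^{-1}\E|\hat\phi(k)|^2$. Thus $\sigma_L^2=L^{-1}\sum_{k\in\T_L}\s(k)$. Constants $c,C,\delta>0$ may depend on the model but never on $L$.
\end{notation}

\begin{theorem}\label{T:phases}
Let $v\in(0,\infty]$.
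\begin{enumerate}
\item[(i)] If $\beta>1$, there are $C,\delta>0$ such that, for all $L$ and all $t\in(0,\pi]$,
\[
\frac1L\sum_{k\in\T_L,\ |k|\leq t}\s(k)\leq Ct^\delta .
\]
\item[(ii)] If $\beta<1$ and $f(u)=\sum_nf_ne^{2\pi inu}$ is a real trigonometric polynomial, then $L^{-1}\sum_xf(x/L)(\phi_x-\bar\phi)$ converges in law to a centred Gaussian of variance $\sum_{n\neq0}|f_n|^2/(4\pi^2\beta|n|)$.
\end{enumerate}
\end{theorem}

Localisation is more often stated with zero boundary conditions, and that version follows.

\begin{corollary}\label{C:Dirichlet}
Let $\phi:\Z\to\Z$ vanish outside $[-N,N]$ and have weight $\exp(-\beta\sum_{x<y}J_{y-x}(\phi_x-\phi_y)^2)$. If $\beta>1$, then $\sup_{N,x}\E[\phi_x^2]<\infty$.
\end{corollary}

\paragraph*{Related works}
For the inverse-square Ising and percolation models, the tail coefficient enters the threshold multiplied by the square of the order parameter \cite{ACCN,IN,DGT}. The corresponding critical identity for the Ising chain is the subject of the recent preprint \cite{Bhattacharya}. The critical temperature of those models therefore depends on the short-range couplings, in contrast with Theorem \ref{T:main}. For height models with faster decaying couplings we refer to \cite{Garban,CDL}.

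\subsection{Outline of the proof}

Jego, Lupu and Qian \cite{JLQ} observe that large Brownian loops on a cylinder project to a Poisson family of intervals with intensity $\theta(b-a)^{-2}\,\d a\,\d b$. This correspondence between a planar conformally invariant model and an inverse-square model on the line reveals a threshold at $\theta=1$. The threshold is decided on a logarithmic scale, and small loops do not move it.

The same threshold appears in \eqref{E:H}. The weight of an isolated unit step is the probability that its location is missed by Poisson intervals with intensity $\beta J_{b-a}$. This comparison explains the value $\beta=1$, but it is only informative when steps are rare. We therefore lift the inverse-square model to the cylinder, absorb its short-range part into the small-scale geometry, and let the planar model supply the exact computation. The estimates of \cite{JLQ} are not used. A two-dimensional extension of the chain, of a different kind, is also central in \cite{Garban}.

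\paragraph*{A solvable model on the cylinder}
Remove from $\C/L\Z$ a small disc around each integer, and think of the discs as conductors held at integer potentials $\phi_j$. Give $\phi$ the weight $e^{-\pi\Ec(\phi)/2}$, where $\Ec$ is the Dirichlet energy. At large distances this is a chain with $\beta=1$. Its partition function is a Riemann theta function, and an identity of Hejhal and Fay expresses its variance through the Bergman kernel and the analytic capacity. The identity holds for conductors of \emph{any} shape and position. It is a geometric form of the free-fermion solvability noticed in \cite{GHM}.

\paragraph*{Deforming the conductors}
A $K$-quasiconformal map changes $\Ec$ by a factor at most $K$. If $K<\beta$, a correlation inequality then bounds the variance of the chain by that of every $K$-quasiconformal image of the solvable model (Section \ref{S:cylinder}). We choose a map which bends the line of conductors at all scales between $1$ and $r$, so that the harmonic measures from the two ends of the cylinder become nearly singular.

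\paragraph*{Separating the two ends}
In this geometry we construct a holomorphic function with positive real part whose size differs by a factor $r^\delta$ between the two ends (Section \ref{S:separate}). It is built from a random walk indexed by the logarithm of the scale. The link between singular harmonic measures and the existence of such functions goes back to \cite{BW,BCGJ}; we need a quantitative form of it. This function forces the variance to be small, which settles $\beta>1$. Duality then gives $\beta<1$, and the undeformed cylinder gives $\beta=1$ (Section \ref{S:proofs}).

\subsection{Remaining questions}

Our exponent $\delta$ is not optimal. The picture of rare steps suggests the value $2(\beta-1)$ for $\beta$ close to $1$. At $\beta=1$ we do not show that $\sigma_L^2(v)/\log L$ converges. Finally, the statements for $\beta\leq1$ are proved for periodic boundary conditions only.

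\section{Preliminaries}

\subsection{Symbols and duality}

Duality does not preserve the positivity of the couplings, so we enlarge the class of models. A \emph{symbol of slope $\beta$} is a continuous even function $a$ on $[-\pi,\pi]$ which is positive off $0$ and satisfies $a(k)\sim\beta|k|$ as $k\to0$. We call it \emph{critical} if $a(k)=|k|+O(k^2)$. Set
\[
Q(\phi)=\frac1L\sum_{k\in\T_L}a(k)|\hat\phi(k)|^2,\qquad Q^*(f)=\frac1L\sum_{k\in\T_L}\frac{|\hat f(k)|^2}{a(k)} .
\]
We define the chains as before with $\pi Q$ in place of $H_L$, and write $\s_{a,v}$ for $\s$ when needed. The model \eqref{E:H} has the symbol $a(k)=\frac{2\beta}\pi\sum_nJ_n(1-\cos nk)$. Since $\sum_nn^{-2}(1-\cos nk)=\pi|k|/2-k^2/4$, this symbol has slope $\beta$, and it is critical under the assumption of Theorem \ref{T:main}(iii). We will prove both theorems for general symbols.

Let $I_n(v)>0$ be the Fourier coefficients of $e^{v\cos2\pi t}$, which are modified Bessel functions. For $v=\infty$ we replace them by $1$. Let $q$ be a random element of $\{q\in\Z^{\Z_L}:\sum_xq_x=0\}$ with weight
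\begin{equation}\label{E:charges}
e^{-\pi Q^*(q)}\prod_xI_{q_x}(v).
\end{equation}
Expand the potential in Fourier series (for $v=\infty$, use Poisson summation) and perform the Gaussian integral. For every real $f$ with zero sum, this gives
\begin{equation}\label{E:Laplace}
\E\big[e^{\langle f,\phi\rangle}\big]=e^{Q^*(f)/4\pi}\,\E\big[\cos Q^*(q,f)\big],
\end{equation}
where $Q^*(\cdot,\cdot)$ is the associated bilinear form. At second order in $f$,
\begin{equation}\label{E:second}
\E\langle f,\phi\rangle^2=\frac{Q^*(f)}{2\pi}-\E\big[Q^*(q,f)^2\big],\qquad
\s_{a,v}(k)=\frac1{2\pi a(k)}-\frac{\E|\hat q(k)|^2}{La(k)^2}.
\end{equation}
In particular $\s\leq1/(2\pi a)$. More generally, for a real linear form $X$ and a constant $b$,
\begin{equation}\label{E:domination}
X^2\leq bQ\quad\Longrightarrow\quad\E[X(\phi)^2]\leq b/2\pi .
\end{equation}

When $v=\infty$, write $q_x=\phi^*_{x+1}-\phi^*_x$. Then $\phi^*$ is the discrete chain with symbol $a^*(k)=4\sin^2(k/2)/a(k)$, and \eqref{E:second} becomes the duality relation of \cite{KH}:
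\begin{equation}\label{E:duality}
a\,\s_{a,\infty}+a^*\s_{a^*,\infty}=\frac1{2\pi}.
\end{equation}
The symbol $a^*$ has slope $1/\beta$, and it is critical if $a$ is.

\subsection{Correlation inequalities}

Both lemmas of this section use Ginibre's duplication argument \cite{Ginibre}. The first one is known \cite{RSD}; we include its short proof.

\begin{lemma}\label{L:monotone}
Let $Q\geq Q'$ be positive definite quadratic forms on the span of a lattice $\mathcal L$. Let $\phi,\phi'\in\mathcal L$ have weights $e^{-\pi Q}$ and $e^{-\pi Q'}$. Then $\E[X(\phi)^2]\leq\E[X(\phi')^2]$ for every real linear form $X$.
\end{lemma}

\begin{proof}
Take $\phi$ and $\phi'$ independent, and put $p=\phi'+\phi$, $p'=\phi'-\phi$. Then $X(\phi')^2-X(\phi)^2=X(p)X(p')$. The pair $(p,p')$ has weight
\[
e^{-\frac\pi4(Q+Q')(p)}\,e^{-\frac\pi4(Q+Q')(p')}\,e^{\frac\pi2(Q-Q')(p,p')}\,\mathbf 1_{\{p-p'\in2\mathcal L\}} .
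\]
This is a product of positive semidefinite kernels, so $\E[X(p)X(p')]\geq0$.
\end{proof}

The second lemma reduces the sine-Gordon chain to the discrete one.

\begin{lemma}\label{L:cosine}
For every $v\in(0,\infty)$ there is $\tau>0$ such that, with $a_\tau=a/(1+\tau a)$,
\[
\s_{a,\infty}\leq\s_{a,v}\leq\s_{a_\tau,\infty}+\tau/2\pi .
\]
\end{lemma}

\begin{proof}
Let $q,q'$ be independent and distributed as in \eqref{E:charges}, with $I_n(v)$ replaced by even weights $\mu(n)$ and $\mu'(n)$ respectively. The pair $p=q+q'$, $p'=q-q'$ has weight $e^{-\frac\pi2Q^*(p)}e^{-\frac\pi2Q^*(p')}\prod_xN(p_x,p'_x)$ on vectors with zero sum. Here
\[
N(m+n,m-n)=\mu(m)\mu'(n),\qquad m,n\in\Z,
\]
and $N$ vanishes on pairs of different parity. If $N$ is positive semidefinite, the previous argument gives $\E|\hat q(k)|^2\geq\E|\hat q'(k)|^2$.

First take $\mu=1$ and $\mu'(n)=I_n(v)$. The kernel $N$ is positive semidefinite because $I_n(v)$ are the Fourier coefficients of a positive function. By \eqref{E:second}, this proves the lower bound.

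Next take $\mu(n)=I_n(v)$ and $\mu'(n)=e^{-\pi\tau n^2}$. Since $I_m(v)\sim(v/2)^{|m|}/|m|!$, the quantity $\Gamma=\sup_mI_m^2/(I_{m+1}I_{m-1})$ is finite. Summing second differences of $\log I_m$ gives $I_m^2\leq\Gamma^{n^2}I_{m+n}I_{m-n}$. Hence
\[
\frac{N(p,p')}{\sqrt{N(p,p)N(p',p')}}\leq\big(\sqrt\Gamma e^{-\pi\tau}\big)^{n^2}\qquad\text{when }p-p'=2n .
\]
For large $\tau$ the normalised kernel is diagonally dominant, so $N$ is positive semidefinite. Now $q'$ has the law \eqref{E:charges} for the symbol $a_\tau$ and $v=\infty$. Applying \eqref{E:second} to both models,
\[
\s_{a,v}\leq\frac1{2\pi a}-\frac{a_\tau^2}{a^2}\Big(\frac1{2\pi a_\tau}-\s_{a_\tau,\infty}\Big)\leq\frac\tau{2\pi}+\s_{a_\tau,\infty}.\qedhere
\]
\end{proof}

Note that $a_\tau$ has the same slope as $a$, and is critical if $a$ is.

\subsection{Integer potentials on conductors}

Let $\Omega$ be the complement in the Riemann sphere of $L\geq2$ disjoint closed Jordan domains $\Gamma_0,\dots,\Gamma_{L-1}$, the \emph{conductors}. For $\phi\in\R^L$, let $u_\phi$ be the continuous function which equals $\phi_j$ on $\Gamma_j$ and is harmonic in $\Omega$. Set $\Ec_\Omega(\phi)=\int_\Omega|\nabla u_\phi|^2$. Denote by $\Bc_\Omega(Z)$ the Bergman kernel on the diagonal, and let
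\[
\gamma_\Omega(Z)=\sup\{|f'(Z)|:f\text{ holomorphic in }\Omega,\ |f|\leq1\}.
\]
Recall that $\Bc_\Omega$ decreases when $\Omega$ grows, and that $\pi\Bc_\Omega(Z)=(1-|Z|^2)^{-2}$ for the unit disc.

\begin{theorem}[Hejhal \cite{Hejhal}, Fay \cite{Fay}]\label{T:Fay}
Let $\phi\in\Z^L$, taken up to a global shift, have weight $e^{-\pi\Ec_\Omega(\phi)/2}$. Then for all $Z\in\Omega$,
\begin{equation}\label{E:Fay}
\pi^2\,\E|\nabla u_\phi(Z)|^2=\pi\Bc_\Omega(Z)-\gamma_\Omega(Z)^2 .
\end{equation}
\end{theorem}

The references state this identity in terms of theta functions, so we give the dictionary. All three terms are conformally covariant, and we may assume that $\partial\Omega$ is analytic. On the Schottky double of $\Omega$, take as $B$-cycles the curves $\partial\Gamma_j$, $j\geq1$, and as $A$-cycles the doubles of arcs from $\partial\Gamma_0$ to $\partial\Gamma_j$. The normalised holomorphic differentials are then $\omega_j=\partial u_{e_j}$, and the period matrix is $i/2$ times the matrix of $\Ec_\Omega$. Thus $\theta(e)/\theta(0)=\E[e^{2\pi i\langle e,\phi\rangle}]$, with the normalisation $\phi_0=0$. By \cite[Corollary 2.12]{Fay}, the Szeg\H{o} kernel $\mathcal S$ with zero characteristic and the normalised bidifferential $\omega$ satisfy
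\[
\mathcal S(x,y)^2=\omega(x,y)+\sum_{i,j}\partial_i\partial_j\log\theta(0)\,\omega_i(x)\omega_j(y).
\]
Take for $x,y$ the point $Z$ and its mirror image. By \cite[Chapter VI]{Fay}, the three terms become $-(2\pi\mathcal S_\Omega(Z))^2$, $-\pi\Bc_\Omega(Z)$ and $4\pi^2\E|\partial u_\phi(Z)|^2$, where $\mathcal S_\Omega$ is the classical Szeg\H{o} kernel of $\Omega$ on the diagonal. Finally $\gamma_\Omega=2\pi\mathcal S_\Omega$ by \cite{Garabedian}.

\subsection{Quasiconformal maps and BMO}

We write $z=x+iy$, and $\HH^\pm$ for the upper and lower half-planes. Besides the measurable Riemann mapping theorem, we use the following classical facts.

\begin{enumerate}
\item[(Q1)] \cite[Chapter 3]{AIM} If $F:\C\to\C$ is $K$-quasiconformal, then so is $F^{-1}$. Composition with $F$ multiplies Dirichlet integrals by at most $K$. We have $\int_A|DF|^2\leq K|F(A)|$ for Borel sets $A$, and for distinct $z,z',z''$,
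\[
\frac{|F(z')-F(z)|}{|F(z'')-F(z)|}\leq C_K\max(t^K,t^{1/K}),\qquad t=\frac{|z'-z|}{|z''-z|}.
\]
\item[(Q2)] \cite{BA} Let $w$ be an increasing homeomorphism of $\R$ such that $|w(I)|\leq\kappa|w(I')|$ for all adjacent intervals $I,I'$ of equal length. Then $w$ extends to a $\kappa^2$-quasiconformal map of $\C$. The extension preserves $\HH^\pm$ and commutes with every real translation that commutes with $w$.
\item[(B)] Let $W$ be a real $r$-periodic function with BMO norm at most $b$. There is an $r$-periodic holomorphic function $f$ on $\HH^+$ such that
\[
\Big|f(x+iy)-\frac1{2y}\int_{x-y}^{x+y}W\Big|\leq Cb ,
\]
where $C$ is universal. In particular $|\Im f|\leq Cb$. The same holds on $\HH^-$.
\end{enumerate}

Statement (B) is a form of Fefferman's theorem \cite[Chapter VI]{Garnett}. That theorem writes $W$ as the sum of a function bounded by $Cb$ and of the real part of a holomorphic function $f$ with $|\Im f|\leq Cb$. Moreover, the Poisson integral of $W$ at $x+iy$ is within $Cb$ of the displayed average.

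\section{From the chain to the cylinder}\label{S:cylinder}

In this section $v=\infty$. We identify the cylinder $\C/L\Z$, completed by its two ends, with the Riemann sphere. The quantity we estimate is
\[
V(y)=\frac2L\sum_{k\in\T_L}k^2e^{-2|k|y}\,\s(k),\qquad y>0 .
\]
It will be compared with the square of
\[
m(y)=\frac{\pi/L}{\sinh(2\pi y/L)} .
\]
This function is decreasing and satisfies, uniformly in $L$,
\begin{equation}\label{E:m}
m(y)\leq\frac1{2y},\qquad|(m^2)'(y)|\leq\frac C{y^3}.
\end{equation}

\subsection{Energy of small conductors}

The next lemma is where the short-range couplings disappear. They only determine how small the conductors have to be.

\begin{lemma}\label{L:energy}
For every $\lambda\geq1$ there is $\varrho\in(0,1/4)$ with the following property. For all $L$ and all $\phi\in\R^{\Z_L}$, there is a Lipschitz function $u$ on $\C/L\Z$ which equals $\phi_j$ on each disc $\overline D(j,\varrho)$ and satisfies
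\[
\frac12\int|\nabla u|^2\leq\frac1L\sum_{k\in\T_L}\frac{|k|}{1+\lambda|k|}|\hat\phi(k)|^2 .
\]
\end{lemma}

\begin{proof}
We may assume that $\bar\phi=0$. Put
\[
u_0(z)=\Re\frac1L\sum_{k\in\T_L}\frac{\hat\phi(k)}{1+\lambda|k|}e^{ikx-|k||y|},\qquad T=\frac1L\sum_{k\in\T_L}\frac{k^2|\hat\phi(k)|^2}{(1+\lambda|k|)^2}.
\]
By Parseval's identity,
\[
\frac12\int|\nabla u_0|^2\leq\frac1L\sum_{k\in\T_L}\frac{|k||\hat\phi(k)|^2}{(1+\lambda|k|)^2},\qquad\sum_j(\phi_j-u_0(j))^2=\lambda^2T .
\]
All frequencies are at most $\pi$. Sobolev's inequality in unit squares on each side of the real line therefore gives $\sum_j\sup_{D(j,1/2)}|\nabla u_0|^2\leq CT$.

Let $\vartheta$ equal $1$ on $D(0,\varrho)$, vanish outside $D(0,\sqrt\varrho)$ and be harmonic in between. Its energy is $4\pi/|\log\varrho|$. Define $u=u_0+\sum_j\vartheta(\cdot-j)(\phi_j-u_0)$. On $D(j,\sqrt\varrho)$ we have $|\nabla u|\leq|\nabla u_0|+|\phi_j-u_0||\nabla\vartheta(\cdot-j)|$. The energy of $u$ in the union of these discs is thus at most $C\lambda^2T/|\log\varrho|$, which is less than $2\lambda T$ for small $\varrho$. Elsewhere $u=u_0$. Adding $\lambda T$ to the bound on $\frac12\int|\nabla u_0|^2$ proves the lemma.
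\end{proof}

\subsection{A bound on the variance}

Given $\varrho$ and a quasiconformal map $F$ of $\C$ with $F(z+L)=F(z)+L$, let $\Omega_F$ be the complement in the completed cylinder of the conductors $F(\overline D(j,\varrho))$, $j\in\Z_L$.

\begin{proposition}\label{P:variance}
Let $K,\lambda\geq1$ satisfy
\begin{equation}\label{E:lower}
a(k)\geq\frac{K|k|}{1+\lambda|k|},\qquad|k|\leq\pi,
\end{equation}
and let $\varrho$ be given by Lemma \ref{L:energy}. Let $F$ be $K$-quasiconformal and conformal on $\HH^+$, with $F(z+L)=F(z)+L$. Then for all $y\geq2$,
\[
\pi\sqrt{V(y)}\leq\sup_{\Im z=y}\Big(m(y-1)^2-|F'(z)|^2\gamma_{\Omega_F}(F(z))^2\Big)^{1/2}+Cy^{-3/2},
\]
where $C$ depends only on $\varrho$.
\end{proposition}

\begin{proof}
Write $\Omega=\Omega_F$. Use $u\circ F^{-1}$, with $u$ from Lemma \ref{L:energy}, as a test function in Dirichlet's principle. By (Q1) and \eqref{E:lower},
\begin{equation}\label{E:compare}
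\tfrac12\Ec_\Omega\leq Q .
\end{equation}
Let $\phi$ be the chain and $U=u_\phi\circ F$. The gradient of $U$ at a fixed point is linear in $\phi$. By Lemma \ref{L:monotone} and \eqref{E:compare}, its second moment is at most the one in the model of Theorem \ref{T:Fay}. Moreover $\Omega$ contains the conformal image of the half-cylinder $\{\Im z>1\}$, completed by its end. For this half-cylinder, $\pi$ times the Bergman kernel is $m(y-1)^2$. Hence
\begin{equation}\label{E:gradient}
\pi^2\,\E|\nabla U(z)|^2\leq m(y-1)^2-|F'(z)|^2\gamma_\Omega(F(z))^2 .
\end{equation}

It remains to relate $U$ to $\hat\phi$. For $k\in\frac{2\pi}L\Z$ put $U_k=L^{-1}\int_0^LU(x+i)e^{-ikx}\,\d x$. Since $U$ is bounded and harmonic above height $\varrho$,
\begin{equation}\label{E:Parseval}
\frac1L\int_0^L|\nabla U(x+iy)|^2\,\d x=2\sum_kk^2e^{-2|k|(y-1)}|U_k|^2 .
\end{equation}
For $k\in\T_L$, consider the error
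\[
X_k=U_k-\frac{\sin(k/2)}{k/2}\,\frac{\hat\phi(k)}L=\frac1L\sum_j\int_{j-1/2}^{j+1/2}\big(U(x+i)-\phi_j\big)e^{-ikx}\,\d x .
\]
In the square $[j-\frac12,j+\frac12]\times[0,1]$, the function $U-\phi_j$ vanishes on a half-disc of radius $\varrho$. The Poincar\'e and trace inequalities, the conformality of $F$ on $\HH^+$ and \eqref{E:compare} give $|X_k|^2\leq CL^{-1}\Ec_\Omega(\phi)\leq CL^{-1}Q(\phi)$. By \eqref{E:domination}, $\E|X_k|^2\leq C/L$. Therefore
\[
\sum_{k\in\T_L}k^2e^{-2|k|(y-1)}\,\E|X_k|^2\leq Cy^{-3}.
\]
Finally, $e^{|k|}\sin(k/2)/(k/2)\geq1$ for $|k|\leq\pi$. The proposition follows from Minkowski's inequality, \eqref{E:Parseval} and \eqref{E:gradient}.
\end{proof}

To use this bound we need lower bounds on $\gamma_\Omega$. They come from functions that take different values at the two ends.

\begin{lemma}\label{L:capacity}
Suppose that all the conductors lie in $\{\Im Z\geq-b\}$. Let $Z_0\in\Omega$ satisfy $\Im Z_0>-b$, and let $Z_1$ be its reflection in the line $\{\Im Z=-b\}$. If $\chi$ is holomorphic in $\Omega$ with $|\chi|\leq1$ and $\chi(Z_1)=0$, then
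\[
\gamma_\Omega(Z_0)\geq|\chi(Z_0)|\,m(\Im Z_0+b).
\]
\end{lemma}

\begin{proof}
The ratio $\sin(\pi(Z-Z_0)/L)/\sin(\pi(Z-Z_1)/L)$ is a M\"obius function of $e^{2\pi iZ/L}$. Its modulus is at most $1$ on $\{\Im Z\geq-b\}$, and its only pole is $Z_1$. Its product with $\chi$ is therefore holomorphic in $\Omega$, and bounded by $1$ by the maximum principle. The derivative of this product at $Z_0$ has the stated modulus.
\end{proof}

\section{Separating the two ends of the cylinder}\label{S:separate}

This section contains the main construction. It does not involve the chain.

\begin{proposition}\label{P:separate}
Let $K\in(1,2)$ and $\varrho\in(0,1/4)$. There are $C_1,\delta>0$ such that the following holds for every $L$ and every real $r\geq4$ with $L/r\in\mathbb N$. There exist
\begin{itemize}
\item a $K$-quasiconformal map $F$, conformal on $\HH^+$, such that $F(z+r)=F(z)+r$ for all $z$, and $|F(z)-z|\leq C_1r$ for $\Im z\geq-1$;
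\item a holomorphic function $h$ on $\Omega_F$ with $\Re h>0$ such that
\[
|h|\leq C_1\ \text{ on }\{\Im Z\geq C_1r\},\qquad|h|\geq r^\delta/C_1\ \text{ on }\{\Im Z\leq-C_1r\}.
\]
\end{itemize}
\end{proposition}

We construct $F$ in Section \ref{SS:map}, holomorphic functions on each side of $F(\R)$ in Section \ref{SS:sides}, and glue them in Section \ref{SS:glue}. Throughout, constants depend only on $K$ and $\varrho$.

\subsection{The deformation}\label{SS:map}

Let $M=\lfloor\log_4r\rfloor$. A \emph{cell of generation $j$} is an interval $r4^{-j}[n,n+1)$ with $n\in\Z$. Cells of generation $M$ have length in $[1,4)$. For $x\in\R$ and $i\geq1$, let $s_i(x)$ be $0,1,-1,0$ according as the $i$-th digit in base $4$ of the fractional part of $x/r$ is $0,1,2,3$. For a small $\eps>0$, define
\[
S_j=s_1+\dots+s_j,\qquad w(x)=\int_0^x\prod_{i=1}^M\big(1+\eps s_i(t)\big)\,\d t .
\]
The measure $\d w$ is a truncation of Kahane's doubling measure \cite{Kahane}. We have $w(x+r)=w(x)+r$. On one period, $s_1,\dots,s_M$ are i.i.d.\ with mean $0$ under $\d x/r$, and i.i.d.\ with mean $\eps/2$ under $\d w/r$.

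Consider two adjacent cells of the same generation. After the first digit at which they differ, one has only digits $3$ and the other only digits $0$. The same is true from the first digit on if they lie in different periods. Consequently,
\begin{equation}\label{E:adjacent}
\text{on adjacent cells of generation $j$, the sequences $(s_i)_{i\leq j}$ differ in at most one entry.}
\end{equation}
So the $w$-lengths of adjacent cells of any generation $j\in\Z$ have ratio at most $(1+\eps)/(1-\eps)$.

Let $I,I'$ be adjacent intervals of length $\ell$, and let $n\geq3$. Approximate them from inside and outside by cells of length in $(\ell/4n,\ell/n]$. At most $8n+2$ cells are involved, so
\[
\frac{|w(I)|}{|w(I')|}\leq\frac{n+2}{n-2}\Big(\frac{1+\eps}{1-\eps}\Big)^{8n+2}.
\]
We fix $n$ large and then $\eps\in(0,1/2)$ small, so that the right hand side is at most $\sqrt K$. By (Q2), $w$ has a $K$-quasiconformal extension $\Phi$ with $\Phi(z+r)=\Phi(z)+r$.

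Let $F$ be the quasiconformal map of $\C$ which fixes $0$ and $r$, is conformal on $\HH^+$, and has the same Beltrami coefficient as $\Phi$ on $\HH^-$. Then $F\circ\Phi^{-1}$ is conformal on $\HH^-$. By uniqueness, $F(\cdot+r)$ is the composition of $F$ with an affine map. This affine map has no fixed point, so it is a translation, and $F(z+r)=F(z)+r$.

By (Q1) and periodicity, $|F(z)-z|\leq Cr$ for $|\Im z|\leq r$. Also $|w(x)-x|\leq r$. The maps $F$ on $\HH^+$ and $F\circ\Phi^{-1}$ on $\HH^-$ induce conformal maps near the ends of $\C/r\Z$. They thus differ from the identity by bounded holomorphic functions, and the maximum principle gives
\begin{equation}\label{E:displacement}
|F(z)-z|\leq Cr\quad(\Im z\geq-1),\qquad|F\circ\Phi^{-1}(\zeta)-\zeta|\leq Cr\quad(\zeta\in\HH^-).
\end{equation}

\subsection{Holomorphic functions on the two sides}\label{SS:sides}

We look for a function on $\R$ which has bounded mean oscillation for both $\d x$ and $\d w$, but whose two means differ by a multiple of $\log r$. Set $\Lambda=\eps M/6$ and, for $0\leq j\leq M$,
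\[
A_j=\max_{0\leq i\leq j}\Big(S_i-\frac{\eps i}6\Big),\qquad B_j=\Lambda+\min_{0\leq i\leq j}\Big(S_i-\frac{\eps i}3\Big).
\]
The sequence $A$ increases from $0$ and the sequence $B$ decreases from $\Lambda$. Taking $i=M$ shows that $A_M\geq B_M$, so they cross. Under $\d x$ the sequence $A$ hardly moves, and under $\d w$ the sequence $B$ hardly moves. The function we want is the level at which they cross. More precisely, let
\[
W^+_j=\max_{i\leq j}\min(A_i,B_i),\qquad W^-_j=\min_{i\leq j}\max(A_i,B_i),\qquad W^\pm=W^\pm_M .
\]
The functions $W_j^\pm$ are constant on cells of generation $j$, with $W_0^+=0$ and $W_0^-=\Lambda$. By \eqref{E:adjacent}, their values on adjacent cells of generation $j$ differ by at most $2$.

\begin{lemma}\label{L:sides}
There are $r$-periodic holomorphic functions $f^\pm$ on $\HH^\pm$ with $|\Im f^\pm|\leq C$ such that, for all $x\in\R$,
\begin{align}
|f^+(x+iy)|+|f^-(x-iy)-\Lambda|&\leq C,&&y\geq r,\label{E:far}\\
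|f^+(x+iy)-W^+(x)|+|f^-(\Phi(x-iy))-W^+(x)|&\leq C,&&1/2\leq y\leq1.\label{E:near}
\end{align}
\end{lemma}

\begin{proof}
By monotonicity, $\min(A_i,B_i)\leq\max(A_j,B_j)$ for all $i,j$. It follows that $0\leq W^--W^+\leq\min_j|A_j-B_j|$. The sequence $A_j-B_j$ changes sign and has steps at most $4$, so
\begin{equation}\label{E:Wclose}
|W^+-W^-|\leq4 .
\end{equation}
Monotonicity also gives
\begin{align*}
0\leq W^+-W_j^+&\leq A_M-A_j\leq\max_{j\leq i\leq M}\big(S_i-S_j-\eps(i-j)/6\big),\\
0\leq W_j^--W^-&\leq B_j-B_M\leq\max_{j\leq i\leq M}\big(S_j-S_i+\eps(i-j)/3\big).
\end{align*}
Fix a cell of generation $j$. Under normalised $\d x$ on this cell, the first right hand side is the maximum of a random walk with bounded steps and drift $-\eps/6$. The same holds for the second one under normalised $\d w$. Both maxima have mean at most $C$.

Let $I$ be an interval and $x\in I$. Let $j$ be the largest integer in $[0,M]$ with $r4^{-j}\geq|I|$, or $j=0$ if $|I|>r$. We claim that
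\begin{equation}\label{E:BMO}
\frac1{|I|}\int_I|W^+-W_j^+(x)|\leq C,\qquad\frac1{|w(I)|}\int_I|W^--W_j^-(x)|\,\d w\leq C .
\end{equation}
For $|I|>r$ this follows from the case of one period. Otherwise $I$ meets at most two cells of generation $j$, and on these the values of $W_j^\pm$ differ by at most $2$. If $j=M$, this is enough. If $j<M$, then $I$ is longer than a quarter of a cell, so its mass is comparable to that of these cells for both measures. The bound on the two maxima then gives \eqref{E:BMO}.

Thus $W^+$ and $W^-\circ w^{-1}$ have BMO norm at most $C$. Let $f^+$ and $f^-$ be the functions associated with them by (B), on $\HH^+$ and $\HH^-$ respectively. The estimate \eqref{E:far} is the case $j=0$ of \eqref{E:BMO}.

For \eqref{E:near}, write $\Phi(x-iy)=\xi-i\eta$. By (Q1) applied to $\Phi$, the interval $[\xi-\eta,\xi+\eta]$ is contained in $w([x-C,x+C])$. The interval $[x-C,x+C]$ meets a bounded number of cells of generation $M$, so $W^\pm$ vary by a bounded amount on it. Now \eqref{E:near} follows from (B) and \eqref{E:Wclose}.
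\end{proof}

\subsection{Proof of Proposition \ref{P:separate}}\label{SS:glue}

We glue $f^+$ and $f^-$ smoothly, and then move the failure of holomorphy into the conductors. The second step is an elementary instance of Vitushkin's scheme \cite{Vitushkin}.

Let $\widetilde W(x)=\int_x^{x+1}W^+$. This real function is $2$-Lipschitz and within $2$ of $W^+$. Let $\vartheta:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1/2]$ and to $1$ on $[1,\infty)$. Define $G$ by
\[
G(F(z))=\widetilde W(x)+\vartheta(y)\big(f^+(z)-\widetilde W(x)\big)+\vartheta(-y)\big(f^-(\Phi(z))-\widetilde W(x)\big).
\]
Then $G$ is continuous, $r$-periodic and locally in $W^{1,2}$, and $|\Im G|\leq C$. Both $f^+\circ F^{-1}$ and $f^-\circ\Phi\circ F^{-1}$ are holomorphic where they are used. Hence $\bar\partial G$ vanishes outside $F(\{|y|\leq1\})$, and by \eqref{E:near},
\[
|\bar\partial G|\leq C|DF^{-1}| .
\]

For $j\in\Z$, let $R_j=[j-\frac12,j+\frac12]\times[-1,1]$ and $\ell_j=|F(j+1)-F(j)|$. Put
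\[
P_j(Z)=\frac1\pi\int_{F(R_j)}\bar\partial G(T)\Big(\frac1{Z-T}-\frac1{Z-F(j)}\Big)\d T,
\]
where $\d T$ is area measure. Away from $F(j)$ we have $\bar\partial P_j=\mathbf 1_{F(R_j)}\bar\partial G$. We claim that
\begin{equation}\label{E:Pj}
|P_j(F(z))|\leq C(1+|z-j|)^{-2/K}\qquad\text{whenever }|z-j|\geq\varrho .
\end{equation}
Write $Z=F(z)$. By (Q1), $F(R_j)$ has diameter comparable to $\ell_j$, and $\ell_j/|Z-F(j)|\leq C(1+|z-j|)^{-1/K}$. Reducing the bracket to a common denominator,
\[
|P_j(Z)|\leq\frac{C\ell_j}{|Z-F(j)|}\,Y_j,\qquad Y_j=\int_{F(R_j)}\frac{|DF^{-1}(T)|}{|Z-T|}\,\d T .
\]
For a Borel set $A\subset F(R_j)$, the Cauchy--Schwarz inequality and (Q1) give
\begin{equation}\label{E:CS}
\int_A|DF^{-1}|\leq C|A|^{1/2}|F^{-1}(A)|^{1/2}.
\end{equation}
We distinguish two cases.
\begin{itemize}
\item Suppose that $|z-j|\geq3$. By (Q1), $|Z-T|\geq c|Z-F(j)|$ for $T\in F(R_j)$. Then \eqref{E:CS} with $A=F(R_j)$ gives $Y_j\leq C\ell_j/|Z-F(j)|$.
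\item Suppose that $|z-j|<3$. Split $F(R_j)$ into the sets $A_s$ on which $s/2<|Z-T|\leq s$, for dyadic $s\leq C\ell_j$. By (Q1) applied to $F^{-1}$, the set $F^{-1}(A_s)$ has diameter at most $C(s/\ell_j)^{1/K}$. By \eqref{E:CS}, $A_s$ contributes at most $C(s/\ell_j)^{1/K}$ to $Y_j$. Summing over $s$ gives $Y_j\leq C$.
\end{itemize}
This proves \eqref{E:Pj}.

Since $K<2$, the series $P=\sum_{j\in\Z}P_j$ converges locally uniformly outside the conductors. Its sum is $L$-periodic and bounded by $C$ there. By Weyl's lemma, $G-P$ is holomorphic outside the conductors. By \eqref{E:far} it is bounded near the two ends, so it is holomorphic on $\Omega_F$. Choose $C_0$ such that $|\Im(G-P)|<C_0$, and set
\[
h=\exp\Big(\frac\pi{2C_0}(G-P)\Big).
\]
Then $\Re h>0$. By \eqref{E:displacement} and \eqref{E:far}, if $C_1$ is large then $|G|\leq C$ on $\{\Im Z\geq C_1r\}$ and $|G-\Lambda|\leq C$ on $\{\Im Z\leq-C_1r\}$. Since $\Lambda\geq c\log r$, the proposition follows after increasing $C_1$. \qed

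\section{The three regimes}\label{S:proofs}

\subsection{Localisation for $\beta>1$}

\begin{proof}[Proof of Theorems \ref{T:phases}(i) and \ref{T:main}(i)]
By Lemma \ref{L:cosine} we may assume that $v=\infty$. Fix $K$ with $1<K<\min(\beta,2)$. Then \eqref{E:lower} holds for some $\lambda$. Let $\varrho$ be given by Lemma \ref{L:energy}.

Let $y_0$ be a large constant and $y\in[y_0,L]$. Put $r=L/\lceil L/\sqrt y\rceil$, so that $\sqrt y/2\leq r\leq\sqrt y$. Take $F$ and $h$ from Proposition \ref{P:separate}, and let $b=(C_1+1)r$. All the conductors lie in $\{\Im Z\geq-b\}$.

Let $\Im z=y$ and $Z_0=F(z)$, and let $Z_1$ be the reflection of $Z_0$ in $\{\Im Z=-b\}$. If $y_0$ is large, then $\Im Z_0\geq C_1r$ and $\Im Z_1\leq-C_1r$. The function
\[
\chi=\frac{h-h(Z_1)}{h+\overline{h(Z_1)}}
\]
is bounded by $1$ and vanishes at $Z_1$. It also satisfies
\[
|\chi(Z_0)|\geq1-\frac{2|h(Z_0)|}{|h(Z_1)|}\geq1-Cr^{-\delta}.
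\]
Cauchy's estimate for $F(z)-z$ gives $|F'(z)-1|\leq Cr/y$. By Lemma \ref{L:capacity} and \eqref{E:m},
\begin{align*}
m(y-1)^2-|F'(z)|^2\gamma_{\Omega_F}(Z_0)^2
&\leq m(y-1)^2-\big(1-Cr^{-\delta}-Cr/y\big)\,m(y+Cr)^2\\
&\leq Cy^{-2}\big(r^{-\delta}+r/y\big).
\end{align*}
After decreasing $\delta$, Proposition \ref{P:variance} yields
\[
V(y)\leq Cy^{-2-\delta},\qquad y_0\leq y\leq L .
\]

Let $t\leq1/y_0$. If the window $t/2<|k|\leq t$ meets $\T_L$, then $1/t\leq L$ and
\[
\frac1L\sum_{t/2<|k|\leq t}\s(k)\leq Ct^{-2}V(1/t)\leq Ct^\delta .
\]
For $t>1/y_0$, the same bound follows from $\s\leq1/(2\pi a)$. Summing over dyadic windows proves Theorem \ref{T:phases}(i). Theorem \ref{T:main}(i) is the case $t=\pi$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:Dirichlet}]
Take $L>4N+4$ and $|x|\leq N$. Add to $Q$ the sum of $t(\phi_{j+1}-\phi_j)^2$ over the edges of the ring with both endpoints outside $[-N,N]$, and let $t\to\infty$. By Lemma \ref{L:monotone}, the chain conditioned to be constant outside $[-N,N]$ satisfies $\E(\phi_x-\phi_{N+1})^2\leq4\sigma_L^2(\infty)$. As $L\to\infty$, its quadratic form converges to the one in the statement. We conclude with Theorem \ref{T:main}(i).
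\end{proof}

\subsection{Invisibility for $\beta<1$}

\begin{proof}[Proof of Theorems \ref{T:main}(ii) and \ref{T:phases}(ii)]
The ratio $a^*/a$ is bounded. By \eqref{E:second}, Lemma \ref{L:cosine} and \eqref{E:duality},
\begin{equation}\label{E:deficit}
0\leq\frac1{2\pi a}-\s_{a,v}\leq\frac1{2\pi a}-\s_{a,\infty}=\frac{a^*}a\,\s_{a^*,\infty}\leq C\s_{a^*,\infty}.
\end{equation}
The symbol $a^*$ has slope $1/\beta>1$, so Theorem \ref{T:phases}(i) applies to it. Summing \eqref{E:deficit} over $\T_L$ proves Theorem \ref{T:main}(ii).

Now write the random variable of Theorem \ref{T:phases}(ii) as $\langle g,\phi\rangle$, where $g$ has zero sum. For large $L$, its variance in the Gaussian chain is
\[
\frac{Q^*(g)}{2\pi}=\sum_{n\neq0}\frac{|f_n|^2}{2\pi L\,a(2\pi n/L)},
\]
which converges to the stated value. Only frequencies of order $1/L$ are involved. By \eqref{E:second}, \eqref{E:deficit} and Theorem \ref{T:phases}(i) for $a^*$, we thus have $\E[Q^*(q,g)^2]\leq CL^{-\delta}$. It follows that $\E\cos(tQ^*(q,g))\to1$ for every $t\in\R$. By \eqref{E:Laplace}, the Laplace transform of $\langle g,\phi\rangle$ converges to the Gaussian one.
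\end{proof}

\subsection{The critical point}

\begin{proof}[Proof of Theorem \ref{T:main}(iii)]
Let $a$ be critical. By Lemma \ref{L:cosine} we may assume that $v=\infty$. The bound \eqref{E:lower} holds with $K=1$ and some $\lambda$, so we may take $F$ to be the identity.

The function $\cot\pi Z$ is bounded on $\Omega_F$ by a constant $C_2$, and it is within $1/2$ of $\mp i$ when $\pm\Im Z\geq2$. For $\Im Z_0=y\geq2$, apply Lemma \ref{L:capacity} with $b=1$ and
\[
\chi(Z)=\frac{\cot\pi Z-\cot\pi Z_1}{2C_2}.
\]
This gives $\gamma_{\Omega_F}(Z_0)\geq m(y+1)/2C_2$. By Proposition \ref{P:variance} and \eqref{E:m}, there is $c>0$ such that
\[
V(y)\leq\frac{1-c}{4\pi^2y^2}+Cy^{-5/2},\qquad y\geq2 .
\]
On the other hand,
\[
2\int_0^LyV(y)\,\d y=\frac1L\sum_{k\in\T_L}\s(k)\Big(1-(1+2|k|L)e^{-2|k|L}\Big)=\sigma_L^2+O(1),
\]
where we used $\s(k)\leq C/|k|$. The same bound on $\s$ shows that $V$ is bounded. Therefore
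\begin{equation}\label{E:critical}
\sigma_L^2\leq(1-c)\frac{\log L}{2\pi^2}+C ,
\end{equation}
which gives the upper bound.

The symbol $a^*$ is also critical, so \eqref{E:critical} holds for the dual chain, with another constant $c$. By \eqref{E:duality}, $\s_{a,\infty}+\s_{a^*,\infty}=1/(2\pi|k|)+O(1)$. The values of $\sigma_L^2$ for the two chains thus add up to $\log L/(2\pi^2)+O(1)$. The upper bound for the dual chain is then the required lower bound for the original one.
\end{proof}

\end{document}
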